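\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[center,it]{titlesec}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Xb}{\underline{X}}
\newcommand{\etab}{\underline{\eta}}
\newcommand{\omegab}{\underline{\omega}}
\newcommand{\nablas}{\nabla\!\!\!\!/\,}
\newcommand{\ns}{n\!\!\!/}
\newcommand{\qs}{q\!\!\!/}
\newcommand{\hs}{h\!\!\!/}
\newcommand{\p}{\mathsf{p}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Lag}{\mathscr{L}}
\newcommand{\Sp}{\mathbb{S}}
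\newcommand{\hf}{\tfrac12}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{\Large Strong cosmic censorship\\ for slowly rotating Kerr de Sitter cosmologies}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fate of the Cauchy horizon under smooth vacuum perturbations, without symmetry, of slowly rotating Kerr de Sitter data on $\Sp^1\times\Sp^2$. For all nearby data the horizon persists and the metric extends continuously across it. For generic nearby data the maximal development has no extension with continuous metric and locally square integrable Christoffel symbols. Thus near these solutions the $C^0$ formulation of strong cosmic censorship fails and Christodoulou's formulation holds. No lower bound on the radiation entering the black hole is assumed. We derive one from gravitational waves that remain near the photon sphere for an arbitrarily large multiple of the logarithm of their frequency.
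\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the interior of rotating black holes in solutions of
\begin{equation}\label{eq:eve}
\cE(g):=\Ric(g)-\Lambda g=0,\qquad\Lambda>0 .
\end{equation}
The model is the Kerr de Sitter solution with mass $m$ and rotation parameter $a\neq0$. The slice $t=0$ of its maximal extension is periodic, and one period is a closed manifold $\Sigma\simeq\Sp^1\times\Sp^2$. The future development of $\Sigma$ consists of two stationary exteriors, an expanding region and a black hole. The black hole ends at a Cauchy horizon. The metric continues smoothly across this horizon, but the data do not determine the continuation.

Schlue \cite{Sch} asked whether the global picture of a black hole in an expanding universe is dynamically stable, and took a first step by proving decay of the Weyl curvature in the expanding region. Outside the black hole the question has since been answered for small $a$, by Hintz and Vasy \cite{HV18} in the exteriors and by Fournodavlos and Schlue \cite{FS} in the expanding region. Regarding the inside, \cite{Sch} records the expectation that the Cauchy horizon survives at the level of continuous metrics. It leaves open in which sense strong cosmic censorship might then be true. In the formulation of Christodoulou \cite{Ch} the question reads:
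\begin{quote}\itshape
Is the maximal development of generic smooth data near Kerr de Sitter inextendible with a continuous metric and locally square integrable Christoffel symbols?
\end{quote}
We prove that it is, for slow rotation.

\subsection{Basic difficulties}

Radiation that enters the black hole at advanced time $t$ is blueshifted at the Cauchy horizon by a factor $e^{\kappa t}$, where $\kappa$ is the surface gravity of that horizon. For $\Lambda=0$ this acts on polynomial tails. For $\Lambda>0$ the radiation decays exponentially, so the outcome depends on the rates. For nearly extremal charged black holes, numerical work indicates that the decay wins \cite{CCDHJ}.

We therefore need an exponential \emph{lower} bound for generic solutions of the nonlinear equations. For smooth data its rate must not depend on the number of derivatives in which a perturbation is small. The bound must be carried through the dynamical interior, whose stability has to be proved first. Finally, blow-up in one gauge must be converted into a statement about all extensions.

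\subsection{Main result}

We give the set of smooth solutions $d=(\bar g,k)$ of the constraint equations on $\Sigma$ the $C^\infty$ topology, in which it is completely metrizable. The maximal globally hyperbolic development of $d$ is denoted by $\cM_d$, and the Kerr de Sitter data by $d_0$.

An \emph{extension} of $\cM_d$ is a smooth isometric embedding onto a proper open subset of a connected smooth four-manifold with a continuous Lorentzian metric. It is \emph{of class $H^1$} if the components of this metric are in $H^1_{\mathrm{loc}}$. No field equation or symmetry is imposed on the extension.

\begin{theorem}
Let $m>0$ and $0<9\Lambda m^2<1$. There is $a_0>0$ such that for $0<|a|<a_0$ the data $d_0$ have an open neighbourhood $\cU$ with the following properties.
\begin{enumerate}
\item[(i)] For every $d\in\cU$, the spacetime $\cM_d$ contains a region $\cB$, covered by double null coordinates $u,v$, whose future boundary is a bifurcate Cauchy horizon $\{u=\infty\}\cup\{v=\infty\}$. The metric extends across the whole of this horizon as a H\"older continuous metric in $W^{1,p}_{\mathrm{loc}}$ for some $p>1$. Every timelike geodesic is future complete or enters $\cB$.
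\item[(ii)] For all $d$ in a dense $G_\delta$ subset of $\cU$, the spacetime $\cM_d$ has no extension of class $H^1$.
\end{enumerate}
\end{theorem}

In particular the $C^2$ formulation of strong cosmic censorship holds in $\cU$.

\begin{remark}\label{rem:range}
The smallness of $a$ is used only for the stability theorem of \cite{HV18}, quoted as Proposition~\ref{prop:HV}, and for the inequality
\begin{equation}\label{eq:gap}
\sigma:=\frac{\lambda}{2\kappa}<\frac14 .
\end{equation}
Here $\lambda$ is the Lyapunov exponent of the polar photon orbits (Lemma~\ref{lem:rays}). The Theorem holds for all subextremal parameters with $a\ne0$ for which these two statements are true. Exterior stability for large $a$ is reduced to mode stability in \cite{HPV}. Inequality \eqref{eq:gap} fails when $\kappa$ is small compared with $\lambda$, and we do not prove (ii) in that nearly extremal regime.
\end{remark}

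\subsection{Comments on the proof}

In the black hole we use null coordinates $u,v$ and put $\tau=u+v$, $x=v-u$. The Cauchy horizon is at $\tau=\infty$. Since the perturbation decays exponentially in $|x|$, Cauchy stability with an exponential loss reaches a hypersurface $\Sigma_*$ on which $\tau$ grows linearly in $|x|$ (Section~\ref{sec:transition}).

Beyond $\Sigma_*$ the angular derivatives in the main transport equations come with the exponentially small factor $\Omega^2$. We can therefore let high derivatives grow exponentially, and control low derivatives by interpolation. This gives (i), see Section~\ref{sec:interior}.

In Section~\ref{sec:criterion} we rule out $H^1$ extensions under the condition that $X=\Omega\chi$ exceeds $e^{-T/2}$ on most of the slab $T\le v\le T+1$, for a sequence $T\to\infty$. The argument is an integration by parts on the spheres.

To produce such slabs we construct in Section~\ref{sec:waves} a linearised wave of frequency $e^{\varepsilon T}$, carried by the unstable manifold of the polar photon orbits. The flow on this manifold does not contract, so geometric optics stays accurate up to time $T$, however small $\varepsilon$ is. We use polar orbits because the rays leaving them reach every latitude and run parallel to the horizon $v=\infty$. In Section~\ref{sec:generic} we add this wave to given data with amplitude $e^{-T/4}$. It arrives with size at least $e^{-(1/4+\sigma)T}$. By \eqref{eq:gap} this exceeds both the quadratic errors and the threshold $e^{-T/2}$. Baire's theorem then gives (ii).

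\subsection{Relation to earlier work}

For $\Lambda=0$, the $C^0$ stability of the Kerr Cauchy horizon is due to Dafermos and Luk \cite{DL}. That their analysis should adapt to $\Lambda>0$ is noted in \cite[Section 1.6]{DL} and in \cite{Sch,FS}. Our proof of (i) is different and relies on exponential decay. Luk and Sbierski \cite{LS} and Gurriaran \cite{Gu} obtain Lipschitz inextendibility near timelike infinity from assumed asymptotics of the incoming radiation. Cameron and Sbierski \cite{CS} prove inextendibility at the level of integrable Christoffel symbols in spherical symmetry. The closest result to (ii) is the preprint \cite{OAI}. It states the analogue for future extensions of asymptotically flat data near Kerr, also with genericity in the sense of Baire.

For $\Lambda>0$, Hintz and Vasy \cite{HV17} relate the regularity of linear waves at the Cauchy horizon to the spectral gap. Dafermos and Shlapentokh-Rothman \cite{DSR} prove $H^1$ blow-up for linear waves with generic \emph{rough} data. A spherically symmetric nonlinear model with an assumed exponential Price law is treated in \cite{CGNS}. For smooth data on Kerr de Sitter, Dias, Eperon, Reall and Santos \cite{DERS} argued from photon sphere quasinormal modes that Christodoulou's formulation holds. Part (ii) confirms their prediction for the nonlinear equations and slow rotation, and the idea of looking to the photon sphere is theirs.

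Several techniques are borrowed. Lower bounds from geometric optics near trapped rays go back to Ralston; for black holes see \cite{Sb15}. The propagation of Lagrangian states along unstable manifolds for long logarithmic times is familiar from semiclassical scattering theory \cite{NZ}. The symmetric hyperbolic system in a null frame is of the type introduced by Friedrich \cite{Fr}. The interpolation between growing high norms and bounded low norms follows work on stable big bangs \cite{FRS}.

\section{Kerr de Sitter cosmology}\label{sec:kds}

\subsection{General properties}

Put $\varrho^2=r^2+a^2\cos^2\theta$, $\Xi=1+\Lambda a^2/3$ and
\[
\Delta=(r^2+a^2)\Bigl(1-\frac{\Lambda r^2}3\Bigr)-2mr,\qquad\Delta_\theta=1+\frac{\Lambda a^2}3\cos^2\theta .
\]
The inverse metric is given by
\begin{multline}\label{eq:kds}
\varrho^2g^{-1}=\Delta\partial_r^2-\frac{\Xi^2}{\Delta}\bigl((r^2+a^2)\partial_t+a\partial_\phi\bigr)^2\\
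+\Delta_\theta\partial_\theta^2+\frac{\Xi^2}{\Delta_\theta\sin^2\theta}\bigl(a\sin^2\theta\,\partial_t+\partial_\phi\bigr)^2 .
\end{multline}
We assume that $a\ne0$ and that $\Delta$ has three distinct positive roots $r_-<r_e<r_c$. They are the Cauchy, event and cosmological horizons. The Killing fields are spanned by $\partial_t$ and $\partial_\phi$. The surface gravity and the generator of the Cauchy horizon are
\[
\kappa=\frac{|\Delta'(r_-)|}{2\Xi(r_-^2+a^2)},\qquad K=\partial_t+\varpi\partial_\phi,\quad\varpi=\frac a{r_-^2+a^2}.
\]

We use \emph{regular coordinates} $t_*=t+F_1(r)$, $\phi_*=\phi+F_2(r)$. Up to smooth functions, $(F_1',F_2')$ equals $\Xi(r^2+a^2,a)/\Delta$ near $r_-$ and $r_e$, and the negative of this near $r_c$. The metric is then smooth and stationary for $r_--\delta\le r\le r_c+\delta$, with $\delta>0$ small. We write $\p$ for the parameters, including the axis of rotation, and $g_\p$ for the metric. Throughout, $\p$ lies in a small neighbourhood of the parameters of $d_0$.

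\subsection{Coordinates in the black hole}

In $r_-<r<r_e$ let $\ud r_*=\Xi(r^2+a^2)\Delta^{-1}\ud r$ and
\[
\tau=u+v=2\kappa r_*,\qquad x=v-u=2\kappa t,\qquad\vartheta=(\theta,\phi-\varpi t)\in\Sp^2 .
\]
We fix the constant in $r_*$ so that $\tau\le3$ lies in $r>r_e-\delta$, and we only use these coordinates for $\tau\ge0$. The ends $x\to\pm\infty$ adjoin the two exteriors. The isometry $(t,\phi)\mapsto(-t,-\phi)$ exchanges them.

The functions $(v,e^{-\tau},\vartheta)$ form a smooth coordinate system up to $r=r_-$, compatible with the regular coordinates. Consequently
\begin{equation}\label{eq:regular}
v=\kappa t_*+O(1),\qquad\partial_v=\partial_u+\kappa^{-1}K,\qquad e^{\tau}\partial_u\text{ is smooth at }r=r_- .
\end{equation}
Since $a/(r^2+a^2)-\varpi=O(\Delta)$ and $|\Delta|\simeq e^{-\tau}$, formula \eqref{eq:kds} becomes
\begin{equation}\label{eq:form}
g^{-1}=-e^\tau q_0\,(\partial_u\otimes\partial_v+\partial_v\otimes\partial_u)+q .
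\end{equation}
Here $q_0>0$ and the components of $q$ are smooth functions of $(e^{-\tau},\vartheta)$ and $\p$. The angular block $\qs$ of $q$ is positive definite, because $a\varpi<1$.

We write $|\cdot|_k$ for the pointwise size of the components of a tensor and of their derivatives up to order $k$. In the black hole this refers to $\partial_u$, $\partial_v$ and the round sphere. In the exterior it refers to the regular coordinates.

\subsection{Rays leaving the photon region}

Let $K_0$ be the minimum of $\Xi^2(r^2+a^2)^2/\Delta$ on $(r_e,r_c)$, attained at $r_0$, and let $R=\Xi^2(r^2+a^2)^2-K_0\Delta$. Since $\Delta<r^2+a^2$ for $r>0$, we have $K_0>\Xi^2a^2$, and so $R(0)<0$. The quartic $R$ is positive near $-\infty$ and on $[r_-,r_e]$, so it has two roots below $r_-$. Its only other root is therefore $r_0$, with multiplicity exactly two.

Let $S(r)$ be the smooth square root of $R$ with the sign of $r-r_0$. Define a set $\Lag$ of null covectors over $r_--\delta\le r\le r_c+\delta$ by
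\[
\xi_t=-1,\quad\xi_\phi=0,\quad\Delta\xi_r=S(r),\quad\Delta_\theta\xi_\theta^2+\frac{\Xi^2a^2\sin^2\theta}{\Delta_\theta}=K_0 .
\]
The poles of $\xi_r$ cancel in the regular coordinates. The angular conditions describe a smooth torus in $T^*\Sp^2$, consisting of nonzero covectors along the meridians. We parametrize it by $(\theta,\phi_*)$, with $\theta$ running through a full great circle. Thus $\Lag$ is a smooth stationary Lagrangian submanifold. Away from the axis it is a double cover of spacetime.

\begin{lemma}\label{lem:rays}
There are coordinates $(t',y,\theta',\phi')$ on $\Lag$ in which a positive stationary multiple of the geodesic vectorfield is
\begin{equation}\label{eq:H}
H=\partial_{t'}+\lambda y\partial_y+c_1\partial_{\theta'}+c_2\partial_{\phi'},
\end{equation}
with constants $\lambda>0$, $c_1$, $c_2$. Here $y=y(r)$ vanishes at $r_0$, $\theta'=\theta'(\theta)$, and $t'-t_*$, $\phi'-\phi_*$ are smooth functions of $(r,\theta)$. Inequality \eqref{eq:gap} holds for small $|a|$.
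\end{lemma}

\begin{proof}
Along the Hamilton flow of $\hf\varrho^2g^{-1}$ we have $\dot r=S(r)$ and $\dot\theta=\Delta_\theta\xi_\theta>0$. Each of $\dot t_*$, $\dot\phi_*$ is a smooth function of $r$ plus a smooth function of $\theta$. Since $r_0$ is a simple zero of $S$, there is a coordinate $y$ with $\dot y=S'(r_0)y$. There is also an angle $\theta'$ with constant speed.

A function of $r$ vanishing at $r_0$ is the derivative along the flow of a smooth function of $r$. A function of $\theta$ with zero mean in $\theta'$ is the derivative of a smooth function of $\theta$. Subtracting such functions makes $\dot t'$ and $\dot\phi'$ constant. This gives \eqref{eq:H} with
\[
\lambda=\frac{S'(r_0)}{K_0-\Xi^2a^2\langle\sin^2\theta/\Delta_\theta\rangle},
\]
where the brackets denote the mean in $\theta'$. As $a\to0$ we have $\lambda\to\sqrt{1-9\Lambda m^2}/(3\sqrt3\,m)$, while $r_-\sim a^2/(2m)$ and $\kappa\sim m/a^2\to\infty$.
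\end{proof}

From now on $\sigma\le\sigma_0<1/4$ for all $\p$ under consideration.

\subsection{Perturbations of the exterior}

Let $\cS=\{t_*\ge0,\ r_e-\delta\le r\le r_c+\delta\}$. There $t_*$ is chosen to be a time function, and the two lateral boundaries are spacelike future boundaries.

\begin{proposition}[{\cite[Theorem 11.2]{HV18}}]\label{prop:HV}
Let $|a|$ be small. There are $\nu>0$ and a smooth map of Fr\'echet spaces, defined for smooth pairs of symmetric $2$-tensors on $\cS\cap\{t_*=0\}$ near the Kerr de Sitter data, with the following property. It assigns to each pair parameters $\p$ and a tensor $\tilde g$ on $\cS$ that is $O(e^{-\nu t_*})$ with all derivatives. If the pair satisfies the constraints, then $g_\p+\tilde g$ solves \eqref{eq:eve} with these data.
\end{proposition}

The gauge of \cite{HV18} is anchored at $a=0$, so $\tilde g$ need not vanish for exact Kerr de Sitter data. We can arrange that it does. Up to a constant factor, $\partial_t$ is the divergence of the Killing spinor formed from the simple eigenvalue and eigenform of the self-dual Weyl tensor. It is thus a smooth function of the $3$-jet of the metric. If $g_\p+\tilde g$ is locally isometric to Kerr de Sitter, it therefore has a Killing field $\partial_{t_*}+O(e^{-\nu t_*})$. For large $t_*$ a diffeomorphism $\mathrm{id}+O(e^{-\nu t_*})$ straightens this field. It makes the metric stationary, hence equal to $g_\p$. We pull back all solutions by this one diffeomorphism, shift $t_*$, and decrease $\delta$.

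Compose this map with the evolution from $\Sigma$ over a finite time, using the reduced equations in wave map gauge. For $d$ near $d_0$ we obtain parameters $\p_\pm(d)$ and metrics on two copies of $\cS$. We denote the metric on the copy adjoining $x=+\infty$ by $g_d$. Let $\|\cdot\|_k$ be the norm of $H^k\times H^{k-1}$ on $\Sigma$. By smoothness, for each $d$ and $k$ there is $k'$ such that for small $\|z\|_{k'}$
\begin{equation}\label{eq:taylor}
\begin{gathered}
\|Dg_d[z]\|_{C^k(\cS)}+|\p_+(d+z)-\p_+(d)|\lesssim\|z\|_{k'},\\
\|g_{d+z}-g_d-Dg_d[z]\|_{C^k(\cS)}\lesssim\|z\|_{k'}^2 .
\end{gathered}
\end{equation}

The two copies of $\cS$ are joined by the spacelike cylinder $\tau=0$ in the black hole, and by the spacelike cylinder $r=r_c+\delta/2$ in the expanding region. The rest of the region between $\Sigma$ and these cylinders is relatively compact, so it is controlled by Cauchy stability. For $d$ near $d_0$ the development of the second cylinder is future geodesically complete. This is \cite[Theorem 1.2]{FS}; for unrestricted parameters see \cite[Theorem 1.1, Remarks 1.2 and 1.4]{HV24}.

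\begin{lemma}\label{lem:complete}
A future inextendible timelike geodesic that stays in $\cS$ is future complete.
\end{lemma}

\begin{proof}
Let $n$ be the unit tangent and $w=n(t_*)\simeq|n|$. Put $I=1+|g(n,\partial_t)|+|g(n,\partial_\phi)|$. Then $|\ud I/\ud t_*|\lesssim e^{-\nu t_*}w$. The distance of $r$ from $[r_e,r_c]$ tends to zero, since otherwise the geodesic would leave $\cS$.

We claim that $w$ decreases whenever $t_*$ and $w/I$ are large enough. Along any sequence on which both tend to infinity, translates of $n/w$ subconverge to a null vector of $g_\p$ orthogonal to both Killing fields. For $r_e<r<r_c$ these fields span a timelike plane. So the limit is the generator of the event or the cosmological horizon. Hence $\ud\log w/\ud t_*=\nabla^2t_*(n/w,n/w)$ converges to minus the surface gravity of that horizon, and the claim follows.

Thus $w(t_*)\lesssim1+\int_0^{t_*}e^{-\nu t}w\,\ud t$. By Gronwall's inequality $w$ is bounded, so the proper time is infinite.
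\end{proof}

\begin{lemma}\label{lem:korn}
For a vectorfield $Y$ on $\cS\cap\{t_*\le t_1\}$ with $t_1\ge2$, and $k\ge2$,
\[
\|Y\|_{C^k}\lesssim t_1\|\Lie_Yg_d\|_{C^k}+\|Y\|_{C^1(t_*\le1)},
\]
with a constant independent of $t_1$. The same holds if the range of $r$ is reduced.
\end{lemma}

\begin{proof}
The identity $\nabla^2Y=\Riem*Y+\nabla\Lie_Yg$ controls $Y$ on bounded time intervals. It also reduces the claim to a bound in $C^1$. Together with the compactness of $C^2\subset C^1$, it shows that on each slab $i\le t_*\le i+2$ there is a Killing field $Y_i$ of $g_\p$ with
\[
\|Y-Y_i\|_{C^2}\lesssim\|\Lie_Yg_\p\|_{C^1}\lesssim\|\Lie_Yg_d\|_{C^1}+e^{-\nu i}\|Y\|_{C^2}.
\]
The fields $Y_i$ are stationary. Comparing them on overlaps gives, for large $i$,
\[
|Y_{i+1}|\le(1+Ce^{-\nu i})|Y_i|+C\|\Lie_Yg_d\|_{C^1}.
\]
The claim follows by iteration.
\end{proof}

\section{Transition region}\label{sec:transition}

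Let
\[
\tau_*(x)=\tau_0+c\sqrt{1+x^2},\qquad\cT=\{0\le\tau\le\tau_*(x)\},\qquad\Sigma_*=\{\tau=\tau_*(x)\}.
\]
The constants are chosen in the following order. First $c>0$ is small, depending only on $(\Lambda,m,a)$. Then a number of derivatives $N$ is large, then $\tau_0$ is large, and finally $\cU$ is small. For this order to be possible, the rate $A$ in the next lemma has to be independent of $k$.

\begin{lemma}\label{lem:correct}
There is $A\ge1$, depending only on $(\Lambda,m,a)$, with the following property. Let $c\le1/(10A)$, let $k\ge10$, and let $\epsilon_k>0$ be small. Suppose that $g^\flat$ is a smooth metric on $\cT$ which solves \eqref{eq:eve} for $\tau\le1$ and satisfies
\begin{equation}\label{eq:flat}
|g^\flat-g_{\p_\pm}|_{k+10}\le\epsilon_ke^{-4A\tau_*(x)}\qquad(\pm x\ge0).
\end{equation}
Then there is a smooth solution $g$ of \eqref{eq:eve} on $\cT$, equal to $g^\flat$ for $\tau\le1$, with
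\begin{equation}\label{eq:correct}
|g-g^\flat|_k(\tau,x)\le C_ke^{A\tau}\sup_{\tau'\le\tau,\ |x'-x|\le A(\tau+1)}|\cE(g^\flat)|_{k+3}.
\end{equation}
\end{lemma}

\begin{proof}
We impose the wave map gauge relative to $g^\flat$. The gauge one-form vanishes for $\tau\le1$ and satisfies a homogeneous wave equation, so it suffices to solve the reduced equation.

The metric $g^\flat$ has the form \eqref{eq:form} with bounded coefficients. In the frame $e^{\tau/2}\partial_\tau$, $e^{\tau/2}\partial_x$, $\partial_\vartheta$ it is uniformly nondegenerate. Its connection coefficients are $O(e^{\tau/2})$ and its curvature is $O(e^\tau)$, together with their coordinate derivatives. Express $w=g-g^\flat$ in this frame, and put $\mathcal D=(\partial_\tau,\partial_x,e^{-\tau/2}\partial_\vartheta,1)$. After division by the coefficient of $\partial_\tau^2$ the reduced equation reads
\[
\bigl(-\partial_\tau^2+\partial_x^2+e^{-\tau}q_1^{\alpha\beta}\partial_\alpha\partial_\beta\bigr)w+q_2\cdot\mathcal Dw=q_3\cdot\cE(g^\flat)+\mathcal N,\qquad q_1^{\tau\tau}=0 .
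\]
Here $q_1$ and $q_2$ are bounded with their derivatives. The term $\mathcal N$ is at least quadratic in $w$ and includes the quasilinear part. Its coefficients and $q_3$ are $O(e^{A_0\tau})$ with their derivatives, for a fixed $A_0$.

Along causal curves $|\ud x/\ud\tau|$ is bounded. For large $A$, the hypersurface $\Sigma_*$ and the sides of the truncated cone $|x'-x|\le A(\tau-\tau')+1$ are therefore spacelike. Let $\mathbb E_l$ be the energy, on the slices of this cone in $\cT$, of $w$ and its derivatives of order at most $l$ along $\partial_x$ and the rotations. It is comparable to the squared $L^2$ norm of $\mathcal D$ applied to these derivatives.

Assume that $|w|_k\le e^{-2A\tau}$. Commutators with the second order part carry the factor $e^{-\tau}$, of which only $e^{-\tau/2}$ is needed to form $\mathcal D$. Commutators with $q_2\cdot\mathcal D$ are bounded by $\mathbb E_{l-1}^{1/2}$. Hence for $l\le k+2$
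\[
\mathbb E_l'\le(A_1+C_ke^{-\tau/2})\mathbb E_l+C_k\mathbb E_{l-1}+C_ke^{2A_0\tau}\|\cE(g^\flat)\|_{H^l}^2,
\]
with $A_1$ independent of $k$. By induction on $l$, all these energies are bounded by $C_ke^{(A_1+2A_0+1)\tau}$ times the square of the supremum in \eqref{eq:correct}.

Sobolev embedding, and the equation for the $\tau$-derivatives, give \eqref{eq:correct} for large $A$. In the cone $\tau_*(x')\ge\frac9{10}\tau_*(x)-1$, so \eqref{eq:flat} and \eqref{eq:correct} improve the assumption on $w$. Existence and smoothness follow by the usual continuation argument.
\end{proof}

By a \emph{chart} for $d$ we mean a time oriented embedding of $\cT$ into $\cM_d$, with acausal image of $\Sigma_*$, such that the pulled back metric satisfies
\begin{equation}\label{eq:chart}
|g-g_{\p_\pm(d)}|_{N+10}\le e^{-4\tau}\qquad(\pm x\ge0).
\end{equation}

Every $d\in\cU$ has a chart. For $0\le\tau\le3$ and large $|x|$, let $\Phi_\p$ be the change from $(\tau,x,\vartheta)$ to the regular coordinates of $g_\p$. Pull back the exterior solutions by $\Phi_{\p_\pm(d)}$, and join the two ends by Cauchy stability. This gives a solution on $0\le\tau\le3$. Cut it off in $2\le\tau\le3$ to the metrics $g_{\p_\pm}$, which we interpolate in $|x|\le1$. Call the result $g_d^\natural$.

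Let $\nu'=\nu/(5\kappa)$, with the surface gravity of $d_0$. Then
\[
|g_d^\natural-g_{\p_\pm}|_{N+40}=o(1)\,e^{-2\nu'|x|}\qquad\text{as }d\to d_0 .
\]
For small $c$, Lemma~\ref{lem:correct} yields a solution $g_d^\circ$ on $\cT$, equal to $g_d^\natural$ for $\tau\le2$, with
\begin{equation}\label{eq:ref}
|g_d^\circ-g_{\p_\pm}|_{N+30}=o(1)\,e^{-\nu'|x|}\qquad\text{as }d\to d_0 .
\end{equation}
It is a development of the cylinder $\tau=0$, so it embeds in $\cM_d$. We call it the \emph{reference chart}. We take $\cU$ so small that it satisfies \eqref{eq:chart}, and also \eqref{eq:flat} with $k=N+10$, with a factor $2$ to spare.

\section{Stability of the Cauchy horizon}\label{sec:interior}

\subsection{Double null gauge}

Fix a chart. Extend $u,v$ from $\Sigma_*$ as optical functions, and keep $\vartheta$ constant along the generators of the level sets of $v$. We keep the names $u,v,\vartheta$ for the new coordinates. Then
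\begin{equation}\label{eq:dn}
g=-4\Omega^2\ud u\,\ud v+\gamma_{AB}(\ud\vartheta^A-b^A\ud v)(\ud\vartheta^B-b^B\ud v),\qquad\Omega^2=e^{-\tau+2\varphi}.
\end{equation}
We use the conventions of \cite[Chapter 1]{Ch} and \cite{Sch}. Thus $\Lb=\partial_u$, $L=\partial_v+b$, $\omega=L\log\Omega$, $\omegab=\Lb\log\Omega$, and $D$ is the projected Lie derivative along $L$. We set $X=\Omega\chi=\hf D\gamma$ and $\Xb=\Omega\underline\chi$, and collect the variables in
\[
\Upsilon=(\gamma,\gamma^{-1},\varphi,b,X,\Xb,\omega,\omegab,\eta,\etab).
\]

Below, $*$ denotes contractions formed with $\gamma$. The letter $F$ denotes a linear combination of $\Lambda$, the Gauss curvature, $\nablas\eta$, $\nablas\etab$, and terms quadratic in $(\eta,\etab)$. The structure equations express the null components of the Weyl curvature as
\begin{equation}\label{eq:weyl}
\begin{gathered}
\Omega^2\alpha[W]=-DX+2\omega X+X*X,\qquad\Omega\beta[W]=\nablas*X+X*(\eta,\etab),\\
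\Omega^2\rho[W],\ \Omega^2\sigma[W]=X*\Xb+\Omega^2F,
\end{gathered}
\end{equation}
and likewise for the conjugate components. After the curvature is eliminated they give
\begin{subequations}\label{eq:transport}
\begin{gather}
\partial_u\gamma=2\Xb,\qquad\partial_u\varphi=\omegab+\hf,\qquad\eta+\etab=2\nablas\varphi,\label{eq:t1}\\
\partial_u\etab=\nablas*\Xb+\Xb*(\eta,\etab),\qquad D\eta=\nablas*X+X*(\eta,\etab),\label{eq:t2}\\
\partial_uX,\ \partial_u\omega,\ D\Xb,\ D\omegab=X*\Xb+\Omega^2F,\qquad\partial_ub=2\Omega^2(\eta-\etab)^\sharp .\label{eq:t3}
\end{gather}
\end{subequations}

Let $\cB=\{\tau\ge\tau_*(x)\}$. Let $f(v)$ be the value of $e^{-\tau/2}$ on the sphere of $\Sigma_*$ with coordinate $v$. By symmetry, $f(u)$ is its value on the sphere with coordinate $u$. On $\Sigma_*$ we have $\tau\ge\max(\tau_0,c|v|)$. So $f(v)\le e^{-c|v|/2}$, and both $\sup f$ and $\int f$ tend to zero as $\tau_0\to\infty$.

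\begin{proposition}\label{prop:interior}
Let $N$ and then $\tau_0$ be large. For every chart, the development of $\Sigma_*$ contains $\cB$ with a smooth metric \eqref{eq:dn}, and
\begin{gather}
|(X,\omega+\hf,b)|_3\le f(v),\qquad|(\Xb,\omegab+\hf)|_3\le f(u),\label{eq:BA}\\
|(\gamma,\gamma^{-1},\varphi)|_3+|(\eta,\etab)|_2\lesssim1,\label{eq:low}\\
|\Upsilon|_{N-3}\lesssim e^{B\tau}.\label{eq:high}
\end{gather}
Here $B$ is an absolute constant. The implicit constants do not depend on the chart.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:interior}}

Implicit constants may depend on $N$ and $c$, but not on $\tau_0$.

\paragraph{Initial values.}
By \eqref{eq:chart} the metric has the form \eqref{eq:form}, and the $u,v$-derivatives of $q_0$ and $q$ are $O(e^{-\tau})$. In the coordinates of the chart the eikonal equation is
\[
2q_0\,\partial_uw\,\partial_vw=e^{-\tau}q(\ud w,\ud w).
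\]
By the method of characteristics, the double null coordinates exist on the collar $\tau_*-1\le\tau\le\tau_*$. They differ there from those of the chart by $O(e^{-\tau})$. Now use
\[
\frac1{2\Omega^2}=-g^{-1}(\ud u,\ud v),\quad\gamma^{-1}=g^{-1}(\ud\vartheta,\ud\vartheta),\quad b=-2\Omega^2g^{-1}(\ud u,\ud\vartheta).
\]
We find $e^{-2\varphi}=2q_0+O(e^{-\tau})$ and $\gamma^{-1}=\qs+O(e^{-\tau})$, and therefore
\begin{equation}\label{eq:collar}
X,\ \Xb,\ \omega+\hf,\ \omegab+\hf,\ b=O(e^{-\tau}),\qquad\eta,\ \etab=O(1)
\end{equation}
on the collar, with $N+4$ derivatives.

On $\Sigma_*$ itself the jets of the new coordinates are determined algebraically by the jets of $(q_0,q)$. Hence
\begin{equation}\label{eq:data}
\Upsilon=\mathfrak F_0,\qquad X=\hf\partial_v(\qs^{-1})+e^{-\tau}\mathfrak F_1\qquad\text{on }\Sigma_*,
\end{equation}
where $\mathfrak F_0,\mathfrak F_1$ are uniformly smooth functions of the $2$-jet of $(q_0,q)$, and $\partial_v$ refers to the chart.

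\paragraph{A symmetric hyperbolic system.}
We work on the bundle of oriented orthonormal frames $(e_1,e_2)$ of the spheres. There tensor components are functions, and projected covariant derivatives are derivatives along horizontal lifts.

Write $e_A=\Theta\mathring e_A$, where $\mathring e_A$ is orthonormal for the round metric. Here $\Theta=\gamma^{-1/2}$ on $\Sigma_*$ and $\partial_u\Theta=-\Xb^\sharp\Theta$. This identifies the frame bundle of each sphere with $SO(3)$. Let $\partial_1,\partial_2,\partial_3$ be the invariant vectorfields on $SO(3)$, with $\partial_3$ vertical. The horizontal lifts of $\Lb$, $L$ and $\Omega e_A$ take the form $\partial_u$, $\partial_v+b^i\partial_i$ and $E_A=E_A^i\partial_i$.

Let $\Gamma$ stand for the components of $X,\Xb,\omega,\omegab,\Omega\eta,\Omega\etab$, and $\Psi$ for the null components of $\Omega^2W$. With the curvature retained, the structure equations include
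\begin{gather*}
LX,\ L\omegab,\ L(\Omega\eta),\ \Lb\Xb,\ \Lb\omega,\ \Lb(\Omega\etab)=\Gamma*\Gamma+\Psi+\Lambda\Omega^2,\qquad\Lb\Omega=\omegab\Omega,\\
[\Lb,L],\ [\Lb,E_A]=\Gamma*E+(\Gamma*\Gamma+\Psi)\,\partial_3 ,
\end{gather*}
with numerical coefficients suppressed. The vertical terms in the last line are the curvature of the projected connection. That line gives equations for $\partial_ub^i$ and $\partial_uE^i_A$.

The Bianchi equations for $W$ are the same as for $\Lambda=0$, see \cite[Section 2.3]{Sch}. Group $\Psi$ into $\Psi_0,\dots,\Psi_4$, from $\Omega^2\alpha[W]$ to $\Omega^2\underline\alpha[W]$. With suitable constant weights the equations form four pairs
\[
\Lb\Psi_j-\mathcal D_j^*\Psi_{j+1}=\Gamma*\Psi,\qquad L\Psi_{j+1}+\mathcal D_j\Psi_j=\Gamma*\Psi .
\]
Here $\mathcal D_j$ is a combination of $E_1,E_2$ with constant matrix coefficients, and $-\mathcal D_j^*$ has the transposed coefficients. Add the two equations for each of $\Psi_1,\Psi_2,\Psi_3$. Then
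\[
Z=(\Omega,\ b^i,\ E^i_A,\ X,\ \Xb,\ \omega+\hf,\ \omegab+\hf,\ \Omega\eta,\ \Omega\etab,\ \Psi)
\]
satisfies
\begin{equation}\label{eq:sym}
\mathbf A^u\partial_uZ+\mathbf A^v(\partial_v+b^i\partial_i)Z+\mathbf A^AE_A^i\partial_iZ=\mathbf BZ+\mathbf Q(Z,Z).
\end{equation}
The matrices have numerical entries, the $\mathbf A$'s are symmetric, and $\mathbf A^u+\mathbf A^v$ is positive definite. The quadratic form $\mathbf Q$ has constant coefficients.

\paragraph{High derivatives.}
Suppose that the solution exists and satisfies \eqref{eq:BA} on the bounded set $\cB\cap\{\tau<\tau_1\}$. Integrating \eqref{eq:t1} and the first equation of \eqref{eq:t2} in $u$ gives \eqref{eq:low}. In the same way $|\Theta^{\pm1}|_3\lesssim1$, and $|\partial_v\Theta|_2=o(1)$ as $\tau_0\to\infty$.

The vertical component $b^3$ is linear in $\partial_v\Theta$, $X$, $b$ and $\nablas b$, with bounded coefficients. Each $E_A^i$ carries a factor $\Omega$. Together with \eqref{eq:weyl} this shows that $|Z|_1=o(1)$. On the collar $|Z|_{N+1}\lesssim e^{-\tau/2}$ by \eqref{eq:collar}.

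Cut $Z$ off in the collar. The result $\tilde Z$ has compact support on each slice $\mathbb R_x\times SO(3)$ of constant $\tau$, and vanishes for $\tau\le\tau_0-1$. It solves \eqref{eq:sym} up to a source that is bounded in $H^N$. The energy estimate and Moser's inequalities give
\[
\frac{\ud}{\ud\tau}\|\tilde Z\|_{H^N}\le\bigl(B_1+C_N\sup|\tilde Z|_1\bigr)\|\tilde Z\|_{H^N}+C,
\]
with $B_1$ absolute. For large $\tau_0$, Sobolev embedding and \eqref{eq:sym} yield $|Z|_{N-3}\lesssim e^{(B_1+1)\tau}$.

The same bound follows for $\varphi$ from \eqref{eq:t1}. We recover $\Theta$, $\eta$, $\etab$ from $Z$ by dividing by $\Omega$, which costs a factor $e^{\tau/2}$. All components of $\Upsilon$ are bounded, so the tame product estimates on boxes of unit size give \eqref{eq:high} with $B=B_1+2$.

\paragraph{Low derivatives.}
Interpolation between $|\Upsilon|\lesssim1$ and \eqref{eq:high} gives $|\Upsilon|_k\lesssim e^{kB\tau/(N-3)}$. For large $N$ we obtain
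\[
|\Omega^2F|_3+|\partial_ub|_4\lesssim e^{-3\tau/4}.
\]
In particular $|b|_4\lesssim f(v)^{3/2}$. Differentiate the other equations in \eqref{eq:t3} up to three times. The right hand sides, including commutators with $D$, are $O(f(u)f(v)+e^{-3\tau/4})$. Integrate from $\Sigma_*$, along $\Lb$ for $X,\omega$ and along $L$ for $\Xb,\omegab$. With \eqref{eq:collar} this gives
\[
|(X,\omega+\hf)|_3\lesssim f(v)^{3/2}+f(v)\textstyle\int f,
\]
and the conjugate estimate. For large $\tau_0$ this improves \eqref{eq:BA}.

Since $|Z|_1$ stays bounded, \eqref{eq:sym} also bounds all higher derivatives up to $\tau=\tau_1$. The metric thus extends smoothly and nondegenerately to this spacelike hypersurface. Local existence for \eqref{eq:eve} and for the eikonal equation continues it further. Hence $\tau_1$ is arbitrary.\qed

\subsection{Proof of part (i) of the Theorem}\label{sec:parti}

We use the reference chart. A causal curve in $\cB$ along which $\tau\to\infty$ has no endpoint in $\cM_d$. Indeed, its past contains points of $\Sigma_*$ with arbitrarily large $|x|$, and so points of an exterior with arbitrarily large $t_*$. These have arbitrarily large Lorentzian distance from $\Sigma$, whereas this distance is bounded on the past of a point of $\cM_d$. Hence $\cB$ is the entire future of $\Sigma_*$.

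A timelike geodesic from $\Sigma$ either stays in an exterior or crosses one of the two cylinders. In an exterior or in the expanding region it is complete. If it enters $\cT$ then it reaches $\cB$, because $|\ud x/\ud\tau|\le A<1/c$.

It remains to extend the metric. Put $U=-e^{-u}$ and $V=-e^{-v}$. Choose $u_1$ with $\{u=u_1,\,v\ge0\}\subset\cB$. Change the angular coordinates by the flow of the $v$-dependent vectorfield $b(u_1,v,\cdot)$, switched on in $0\le v\le1$. By \eqref{eq:BA} this flow is bounded in $C^3$. The metric becomes
\[
g=-4e^{2\varphi}\ud U\,\ud V+\gamma_{AB}(\ud\vartheta^A-\hat b^A\ud V)(\ud\vartheta^B-\hat b^B\ud V),
\]
and for $v\ge1$ we have, by \eqref{eq:t3},
\[
\hat b=2\int_{U(u_1)}^Ue^{2\varphi}(\eta-\etab)^\sharp\,\ud U' .
\]
By \eqref{eq:transport}--\eqref{eq:low}, locally in $(U,V)$ the coefficients have bounded angular derivatives. Their $U$-derivatives are $O(|U|^{c/2-1})$ and their $V$-derivatives are $O(|V|^{c/2-1})$. The metric is therefore H\"older continuous and nondegenerate up to $UV=0$, and lies in $W^{1,p}_{\mathrm{loc}}$ for $p<(1-c/2)^{-1}$. Evaluating the coefficients at $(\min(U,0),\min(V,0))$ gives the extension.\qed

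\subsection{Comparison of two solutions}

Consider two charts, possibly for different data. We write $\delta$ for the difference of a quantity in the two solutions at equal coordinates in $\cB$.

\begin{lemma}\label{lem:compare}
Let $N\ge3+50(B+1)/c$ and let $T$ be large. For $u_1\le-T/2$ put $\mathcal P=\cB\cap\{u\le u_1,\ v\le T+1\}$. Suppose that $|\delta\Upsilon|\le\epsilon$ on $\mathcal P\cap\Sigma_*$, where $\epsilon\ge e^{-T}$. Then $\delta\Upsilon$ and its angular derivatives up to order two are $O(e^{cT/10}\epsilon)$ on $\mathcal P$.
\end{lemma}

\begin{proof}
On $\mathcal P$ we have $x\ge T$ and $cT\le\tau\le T$. Hence $f(u),f(v)\le e^{-cT/2}$. Put $\iota=2(B+1)/(N-3)\le c/25$. Suppose that a component of $\delta\Upsilon$ is bounded on a sphere by $\epsilon'\ge e^{-T}$. Interpolation with \eqref{eq:high} then bounds two of its angular derivatives by $Ce^{\iota T}\epsilon'$.

Let $\epsilon_1=\epsilon+\sup_{\mathcal P}|\delta(X,\Xb,\omega,\omegab,b)|$. Equation \eqref{eq:t1} gives $|\delta(\gamma,\varphi)|\lesssim T\epsilon_1$. Then \eqref{eq:t1} and \eqref{eq:t2} give $|\delta(\eta,\etab)|\lesssim T^2e^{\iota T}\epsilon_1$. So $\delta\Upsilon$ and two angular derivatives are $O(T^2e^{2\iota T}\epsilon_1)$.

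In the differences of the equations \eqref{eq:t3} every term contains a factor $f(u)$, $f(v)$ or $e^{-\tau}$. This includes the terms produced by $\delta b$ in $D$. Integration gives
\[
\epsilon_1\lesssim\epsilon+T^3e^{(2\iota-c/2)T}\epsilon_1 .
\]
Thus $\epsilon_1\lesssim\epsilon$.
\end{proof}

\section{Obstruction to square integrable connections}\label{sec:criterion}

For a chart and large $T$, define the set of \emph{quiet generators}
\[
\cQ_T=\bigl\{(v,\vartheta)\in[T,T+1]\times\Sp^2:\ |X|(u,v,\vartheta)\le e^{-T/2}\text{ for some }u\ge-T/2\bigr\}.
\]
Let $|\cQ_T|\le4\pi$ be its standard measure.

We need two facts about an extension of a globally hyperbolic spacetime, from \cite{GLS} and \cite[Section 2 and Theorem 3.2]{Sb18}. First, there is a future or a past boundary point, that is, an endpoint of a timelike curve that leaves the spacetime in the corresponding direction. Second, around a future boundary point there is a coordinate box $(y^0,\underline y)$, in which the metric is as close to Minkowski as we wish, and a Lipschitz graph over $\underline y$ with these properties:
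\begin{itemize}
\item The graph lies in the boundary, and the set $\mathcal O$ below it lies in the spacetime.
\item Some future directed timelike geodesic in $\mathcal O$ ends on the graph.
\end{itemize}

\begin{proposition}\label{prop:criterion}
Let $d\in\cU$. Suppose there are $T_j\to\infty$ and charts for $d$ such that the $j$-th chart agrees with the reference chart for $x\le j$, and such that its set of quiet generators satisfies $|\cQ_{T_j}|\to0$. Then no extension of $\cM_d$ of class $H^1$ has a future boundary point.
\end{proposition}

\begin{proof}
Suppose otherwise, and take a box as above. The geodesic has finite length, so it enters $\cB$. Choose a small closed disc of constant $y^0$ in $\mathcal O\cap\cB$. The vertical lines from this disc to the graph lie in $\cB$, and $\tau\to\infty$ along each of them.

Let $n$ be the unit vectorfield along $\partial/\partial y^0$. Measure $\nabla n$ with the Riemannian metric $g+2n^\flat\otimes n^\flat$. After shrinking the box, the $H^1$ assumption gives $|\nabla n|\in L^2(\mathcal O)$. In particular $|\nabla n|$ is integrable along almost every line.

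\emph{Step 1: bounds along the lines.}
Write a dot for the derivative along $n$, and $n=\dot u\Lb+\dot vL+\ns$ with $\ns$ tangent to the spheres. With $U=-e^{-u}$ and $V=-e^{-v}$ we have
\begin{equation}\label{eq:unit}
4\Omega^2\dot u\dot v=4e^{2\varphi}\dot U\dot V=1+|\ns|^2 .
\end{equation}
The Hessian of $v$ vanishes on $\Lb$, and
\[
\nabla^2v(L,L)=-2\omega,\qquad\nabla^2v(L,e_A)=-\etab_A,\qquad\nabla^2v(e_A,e_B)=-\frac{\Xb_{AB}}{2\Omega^2}.
\]
Since $\nabla v$ is null, $|g(\nabla_nn,\nabla v)|\lesssim|\nabla n|\dot v$. By \eqref{eq:unit} we have $|\ns|\le\Omega\dot\tau$. Therefore
\[
|n(\log\dot V)|\lesssim f(v)\dot v+f(u)\dot u+e^{-\tau/2}\dot\tau+|\nabla n|,
\]
and the same holds for $\log\dot U$. The total variation of these two functions along a line is thus at most $C(1+\int|\nabla n|)$, with the same $C$ for every chart.

For large $j$ the coordinates of the $j$-th chart coincide with the reference coordinates near the disc. Moreover the two functions $u$ coincide on the lines, since their relevant level sets are generated from common spheres of $\Sigma_*$. So there are a constant $C_0$ and a set of lines of positive measure on which
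\begin{equation}\label{eq:good}
C_0^{-1}\le\dot U,\dot V\le C_0,\qquad|\ns|\le C_0,
\end{equation}
in the reference chart and in the $j$-th chart for all large $j$.

Those of these lines on which both $u$ and $v$ are unbounded form a null set. Indeed, each spends proper time $\gtrsim\epsilon$ in $\{|U|,|V|\le\epsilon\}$, whose volume is $O(\epsilon^2)$. So on a set of lines of positive measure one of $u,v$ is bounded and the other tends to infinity. At this point we use the following convention, which is also in force in Section~\ref{sec:generic}: \emph{the hypothesis of the proposition is understood to hold at both ends}, that is, also with $u,v$ exchanged, $x$ replaced by $-x$, and a second sequence of charts.

By symmetry we may then assume that $|u|\le C_0$ and $v\to\infty$ on a set of lines of positive measure. Work in the $j$-th chart and put $T=T_j$. Let
\[
\mathcal W=\{|u|\le C_0,\ T\le v\le T+1\},\qquad\ud\mu=\ud u\,\ud v\,\ud\mu_\gamma\simeq e^T\ud\mu_g .
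\]
Each of our lines spends proper time $\gtrsim e^{-T}$ in $\mathcal W$. They therefore fill a subset of $\mathcal W$ whose $\mu$-measure is at least some $c_0>0$ independent of $j$.

\emph{Step 2: integration by parts.}
Choose three cutoffs with values in $[0,1]$:
\begin{itemize}
\item $\chi_0$ is compactly supported in the box and equals $1$ on the lines;
\item $\chi_1\in C_c^\infty((0,\infty))$ equals $1$ on $[C_0^{-1},C_0]$;
\item $\psi\in C_c^\infty([0,\infty))$ equals $1$ on $[0,C_0]$ and satisfies $|y\psi'(y)|\le\epsilon$, where $\epsilon>0$ is arbitrary.
\end{itemize}
The one-form $G=\chi_0\,\chi_1(\dot V)\,\psi(|\ns|)\,\ns^\flat$, extended by zero outside $\mathcal O$, is smooth on the spheres in $\mathcal W$. On the support of the cutoffs, $\dot U$, $\dot V$ and $|\ns|$ are bounded by \eqref{eq:unit}. There we have
\begin{align*}
\nablas_B\ns_A&=g(\nabla_Bn,e_A)-\dot vX_{AB}-\dot u\Xb_{AB}=-\dot vX_{AB}+O(1+|\nabla n|),\\
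\nablas_B\dot V&=e^{-v}\bigl(g(\nabla_Bn,\nabla v)+\nabla^2v(e_B,n)\bigr)=O(1+|\nabla n|),
\end{align*}
and $\nablas\chi_0=O(1)$. The constants depend on $\psi$ but not on $j$. With $e=\ns/|\ns|$ it follows that
\[
\nablas_BG_A=-\chi_0\chi_1\dot v\,\bigl(\psi X_{AB}+|\ns|\psi'\,e_AX_{BC}e^C\bigr)+O(1+|\nabla n|).
\]

Contract this with $e^{-v}X/(|X|^2+e^{-T})$ and integrate over $\mathcal W$. This tensor is $O(e^{-T/2})$. Its angular derivative is $O(|\nablas X|)=O(f(v))$. So the left hand side tends to zero after an integration by parts on the spheres. By the Cauchy--Schwarz inequality the error term contributes
\[
O\Bigl(e^{-T/2}+\Bigl(\int_{\mathcal W\cap\mathcal O}|\nabla n|^2\ud\mu_g\Bigr)^{1/2}\Bigr).
\]
This tends to zero, because the volume of $\mathcal W$ does. We conclude that
\[
\limsup_{j\to\infty}\int_{\mathcal W\cap\mathcal O}\chi_0\chi_1\psi\,\dot V\,\frac{|X|^2}{|X|^2+e^{-T}}\,\ud\mu\le C\epsilon ,
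\]
with $C$ independent of $\psi$.

On our lines the cutoffs equal $1$ and $\dot V\ge C_0^{-1}$. Off the quiet generators, whose measure tends to zero, the fraction is at least $\hf$. So the left hand side is at least $c_0/(2C_0)$. This is a contradiction for small $\epsilon$.
\end{proof}

\section{Trapped gravitational waves}\label{sec:waves}

Fix $d\in\cU$, and let $\lambda,\kappa,\sigma$ refer to $\p=\p_+(d)$. Let $\cS'$ be the part of $\cS$ on the exterior side of $\tau=2$. For large $t_*$, the metrics $g_d$ on $\cS'$ and $g_d^\natural$ in the black hole form one metric $g^\natural$ on $r_--\delta\le r\le r_c+\delta$. In the regular coordinates $g^\natural-g_\p=O(e^{-\nu t_*})$ with all derivatives. The error $\cE(g^\natural)$ is supported in $2\le\tau\le3$.

With respect to $g^\natural$ put
\[
(Ph)_{\alpha\beta}=\Box h_{\alpha\beta}+2R_{\alpha\gamma\beta\delta}h^{\gamma\delta},\qquad\cG h=\dv h-\hf\ud\tr h .
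\]
The linearisation $\cE'$ of $\cE$ and the linearised Bianchi identity take the form
\begin{equation}\label{eq:lin}
\begin{gathered}
\cE'h=-\hf Ph+\hf\Lie_{(\cG h)^\sharp}g^\natural+\cE(g^\natural)*h,\\
(\Box+\Lambda)\cG h=\cG Ph+\cE(g^\natural)*\nabla h+\nabla\cE(g^\natural)*h .
\end{gathered}
\end{equation}

We fix a small $\varepsilon>0$, then a large integer $M$, and then let $T\to\infty$. Set
\[
\mu=e^{\varepsilon T},\qquad t_0=\frac2\nu\log\mu\le\frac T{10\kappa},\qquad t_1=\frac{3T}\kappa .
\]
From now on implicit constants may depend on everything except $T$. An exponent in $\mu^C$ may depend on $d$ and on the number of derivatives, but \emph{not} on $\varepsilon$ or $M$.

\begin{proposition}\label{prop:wave}
There is a real symmetric $2$-tensor $h$ on $t_0-1\le t_*\le t_1$ with the following properties, where norms refer to the regular coordinates.
\begin{enumerate}
\item[(a)] $|h|_k\lesssim\mu^{k+1}e^{-\lambda t_*/2}$. For $t_*\le t_0$, $h$ is supported near $r=r_0$.
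\item[(b)] $|Ph|_k+|\cG h|_k\lesssim\mu^{k+1-M}$ in $\cS'$.
\item[(c)] $|\cE'h|_k\lesssim\mu^{k+3}e^{-\nu'T/2}e^{-\lambda t_*/2}$ for $t_*\ge T/(6\kappa)$.
\item[(d)] $h(K,\cdot)=0$ for $\tau\ge5$.
\item[(e)] Let $\hs$ be the restriction of $h$ to the spheres of constant $(u,v)$. The set of $(v,\vartheta)\in[T,T+1]\times\Sp^2$ such that $|\partial_v\hs|\le e^{-\sigma T}$ at the corresponding point of $\Sigma_*$ has measure $o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the calculus.}
Cover $\Lag$ by finitely many phase charts and their integer translates in $t_*$. Let $I^l$ be the class of tensors that are sums, over these charts, of expressions
\[
\mu^{l+j/2}\int_{\mathbb R^j}e^{i\mu\Phi(\cdot,\zeta)}\mathfrak a(\cdot,\zeta)\,\ud\zeta,\qquad|\mathfrak a|_k\lesssim T^{C_k}e^{-\lambda t_*/2}\quad\text{for all }k .
\]
Here $j=0$ away from the axis and $j=1$ near it. An element of $I^l$ has $k$ derivatives bounded by $C\mu^{l+k+1}e^{-\lambda t_*/2}$.

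We use the standard symbol calculus for such integrals \cite[Section 1]{Du}. It is local, and therefore uniform in $t_*$ by stationarity. The principal symbol is a tensor valued half-density on $\Lag$, twisted by a flat unitary line bundle, and is defined modulo terms smaller by a factor $\mu^{-1}$. The calculus provides the following facts:
\begin{itemize}
\item Every symbol obeying the above bounds occurs, and an element of $I^l$ with vanishing symbol lies in $I^{l-1}$.
\item The operator $\nabla$ maps $I^l$ to $I^{l+1}$ and multiplies the symbol by $i\xi$.
\item The wave operator of $g_\p$ maps $I^l$ to $I^{l+1}$. It acts on symbols by Lie transport of half-densities and parallel transport of tensors along the rays.
\end{itemize}
By \eqref{eq:H}, this transport operator is $\nabla_H+\lambda/2$, up to nonvanishing stationary factors. Since $e^{-\nu t_*}\lesssim\mu^{-2}$, replacing $g_\p$ by $g^\natural$ adds an operator that preserves $I^l$. So $P$ and $\Box+\Lambda$ have the same transport operator.

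\emph{Step 2: transport preserves the symbol bounds.}
Along a ray, $\xi^\sharp$ is parallel and the screen $\xi^\perp/\xi^\sharp$ is Euclidean. In a stationary frame adapted to $\xi^\sharp$ and $\xi^\perp$, the connection matrix is therefore bounded and block triangular, with antisymmetric diagonal blocks. Hence parallel transport grows at most polynomially in $t'$.

The derivatives $\partial_{t'},\partial_{\theta'},\partial_{\phi'}$ commute with $H$. Each $\partial_y$ adds $\lambda$ to the damping coefficient $\lambda/2$. Derivatives of the connection matrix give terms of lower order. Consider now $(\nabla_H+\lambda/2)\mathfrak a=\mathfrak b$ with data at $t'=t_0$. By induction on $k$, the solution obeys the symbol bounds whenever $\mathfrak b$ and the data do, since the time interval has length $O(T)$.

Consequently every solution of the homogeneous transport equation that obeys these bounds is the symbol of some $h\in I^l$ with $Ph\in I^{-M-2}$. It is obtained by finitely many corrections.

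\emph{Step 3: the gauge condition.}
At $t'=t_0$ take as symbol a unit trace-free tensor on the screen, multiplied by $e^{-\lambda t_0/2}$ and by a cutoff that equals $1$ near $y=0$. Such a choice exists on the whole torus. The screen is trivialized by the normal to the meridians, and a flat unitary line bundle over a torus has a unit section with uniformly bounded derivatives. We obtain $h\in I^0$. All corrections will be supported in the flow-out of the cutoff.

The symbol of $\cG$ is $\mathfrak a\mapsto i(\mathfrak a(\xi^\sharp,\cdot)-\hf\xi\tr\mathfrak a)$. It is surjective and commutes with transport. It annihilates our leading symbol, so $\cG h\in I^0$.

Suppose that $\cG h\in I^l$ in $\cS'$, with $-M<l\le0$. By \eqref{eq:lin} its symbol solves the homogeneous transport equation there. Cancel this symbol at $t'=t_0$ by a symbol of order $l-1$, and add the corresponding approximate solution from Step 2. Rays through $\cS'$ stay in $\cS'$ towards the past, so now $\cG h\in I^{l-1}$ in $\cS'$. After finitely many steps we have (a) and (b).

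Let $l_0=\lfloor\nu/(8\kappa\varepsilon)\rfloor$, and take $M\ge l_0$. For $t_*\ge T/(8\kappa)$ we have $\cE(g^\natural)=O(\mu^{-l_0})$, so $(\Box+\Lambda)\cG h\in I^{1-l_0}$. A ray in the black hole left $\cS'$ a bounded time earlier. Order by order, the transport equation thus gives $\cG h\in I^{-l_0}$ for $t_*\ge T/(6\kappa)$. Then $\cE'h\in I^{1-l_0}$ by \eqref{eq:lin}, which implies (c).

\emph{Step 4: the gauge near the Cauchy horizon.}
Add $\Lie_Yg_\p$ to $h$, with $Y\in I^{-1}$ supported on the interior side of $\tau=4$. This does not change $\cE'h$. The symbol of $Y\mapsto(\Lie_Yg_\p)(K,\cdot)$ is
\[
Y^\flat\mapsto i\bigl(\xi(K)Y^\flat+Y^\flat(K)\xi\bigr).
\]
It is invertible because $\xi(K)=-1$. We can therefore achieve $h(K,\cdot)\in I^{-M-2}$ for $\tau\ge9/2$. Subtracting this remainder from $h$, with a cutoff, gives (d). Finally we take the real part of $h$.

\emph{Step 5: the lower bound.}
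A point of $\Sigma_*$ with $T\le v\le T+1$ has $r-r_-=O(e^{-cT})$. The rays through it start where the initial cutoff equals $1$. The change of gauge does not alter the tensor that the principal symbol induces on the screen. So this tensor has size $\simeq e^{-\sigma T}$.

At $r=r_-$ the vector $K$ is the null normal of the horizon. Projection along $K$ maps the tangent plane of a sphere isometrically onto the orthogonal complement of $K$ and $\xi^\sharp$, which represents the screen. By (d), the restriction of the symbol to the sphere also has size $\simeq e^{-\sigma T}$.

Outside any fixed neighbourhood of the poles, \eqref{eq:regular} now gives on $\Sigma_*$
\[
\partial_v\hs=\mu e^{-\sigma T}\operatorname{Re}\bigl(\mathfrak a_+e^{i\mu\psi_+}+\mathfrak a_-e^{i\mu\psi_-}+o(1)\bigr),\qquad\psi_\pm=-\frac v\kappa\pm\int|\xi_\theta|\,\ud\theta .
\]
Here $|\mathfrak a_\pm|\simeq1$ and $|\mathfrak a_\pm|_1\lesssim T^C$. For fixed azimuth, $\psi_\pm$ are coordinates. On squares of side $2\pi/\mu$ in these coordinates the amplitudes are constant up to $o(1)$. The fraction of such a square on which the real part is smaller than $\epsilon$ is $O(\epsilon^{1/2})+o(1)$, as one sees by varying $\psi_+$ alone. This proves (e).
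\end{proof}

\section{Generic blueshift instability}\label{sec:generic}

Let $\cC$ denote the constraint map. In this section $d\in\cU$ is such that $D\cC$ is surjective at $d$. Such data are dense by Lemma~\ref{lem:constraints}, which also provides a right inverse $\mathsf R$ and solutions $d(z)$ of the constraints.

\subsection{Initial data for the wave}

\begin{lemma}\label{lem:data}
Let $k$ and $k'$ be given, and let $M$ be large. There are $z\in\ker D\cC$ with $\|z\|_{k'}\lesssim\mu^C$, and a vectorfield $Y$ with $|Y|_{k+2}\lesssim\mu^C$, such that
\[
|Dg_d[z]-h-\Lie_Yg_d|_k\lesssim e^{-T}\qquad\text{on }\cS'\cap\{t_0\le t_*\le t_1\}.
\]
\end{lemma}

\begin{proof}
Let $\chi(t_*)$ increase from $0$ to $1$ on $[t_0-1,t_0]$. The commutator $[P,\chi]h$ is compactly supported near $r=r_0$. Let $h_1$ be the solution of $Ph_1=[P,\chi]h$ on $\cM_d$ that is supported in the past of this set. Put $h_2=\chi h-h_1$. Then $Ph_2=\chi Ph$, and $h_2=h$ for $t_*\ge t_0$.

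Solving back to $\Sigma$ takes a time $t_0+O(1)$. In the energy estimates this costs a factor $e^{Ct_0}=\mu^{2C/\nu}$. So $h_2=O(\mu^C)$ in any fixed $C^l$ norm. The one-form $\cG h_2-\chi\cG h$ vanishes for $t_*\ge t_0$. By \eqref{eq:lin} and (b), it solves a wave equation whose source is $O(\mu^{C-M})$. It is therefore $O(\mu^{C-M})$, and so is $\cE'h_2$.

Let $z_2$ be the variation of the data on $\Sigma$ induced by $h_2$, and put $z=z_2-\mathsf RD\cC z_2$. Then $z\in\ker D\cC$ and $z-z_2=O(\mu^{C-M})$. Change the Cauchy data of $h_2$ by $O(\mu^{C-M})$, so that they induce $z$ and satisfy the gauge condition on $\Sigma$. Let $h_3$ solve $Ph_3=0$ with these data. As in \cite[Section 2.2]{HV18}, $h_3$ solves the linearised Einstein equations. On $\cS'\cap\{t_*\le t_1\}$ the energy estimate gives
\[
h_3-h_2=O(\mu^{C-M}e^{Ct_1})=O(e^{-T})
\]
for large $M$.

Both $h_3$ and $Dg_d[z]$ are linearised solutions with data $z$. So they differ by some $\Lie_Yg_d$. Both are $O(\mu^C)$, by (a) and \eqref{eq:taylor}. For $t_*\le1$ the vectorfield $Y$ is found from linear wave equations on a fixed compact set, so it is $O(\mu^C)$ there. Lemma~\ref{lem:korn} extends this bound up to $t_1$.
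\end{proof}

\subsection{The nonlinear perturbation}

Let $\mathcal A_j$ be the set of data in $\cU$ that have, for some $T\ge j$, a chart which agrees with their reference chart for $x\le j$ and satisfies $|\cQ_T|\le1/j$.

\begin{proposition}\label{prop:dense}
The interior of $\mathcal A_j$ is dense in $\cU$.
\end{proposition}

\begin{proof}
Fix $d$ as above and a neighbourhood of it. Let $k=N+25$. Take $k'$ so large that \eqref{eq:taylor} holds with $k+2$ derivatives and that the neighbourhood contains a ball for $\|\cdot\|_{k'}$. Only finitely many powers $\mu^C$ will occur. We choose $\varepsilon$ so that all of them are at most $e^{cT/10}$, and then we choose $M$.

Let $s=e^{-T/4}$ and $J=30j$. With $z$ from Lemma~\ref{lem:data}, define the nonempty open sets
\[
\mathcal V_i=\{d'\in\cU:\ \|d'-d(isz)\|_{k'}<s^2\},\qquad i=1,\dots,J .
\]
For large $T$ they lie in the given neighbourhood. Pick any $d_i\in\mathcal V_i$. We will show that one of the $d_i$ lies in $\mathcal A_j$, once $T$ exceeds a bound independent of these choices. It then follows that one of the $\mathcal V_i$ is contained in $\mathcal A_j$.

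\emph{Step 1: a chart for $d_i$.}
We have $\|d_i-d-isz\|_{k'}\lesssim s^2\mu^C$. Put $\p_i=\p_+(d_i)$. By \eqref{eq:taylor} and Lemma~\ref{lem:data}, $|\p_i-\p|\lesssim s\mu^C$ and
\begin{equation}\label{eq:ext}
(\mathrm{id}-isY)^*g_{d_i}=g_d+ish+O(s^2\mu^C)
\end{equation}
for $0\le\tau\le2$ and $t_0\le t_*\le t_1$. Here $\mathrm{id}-isY$ is formed with a fixed stationary exponential map.

Let $\chi(x)$ equal $1$ on $[T/2,3T]$ and have support in $[T/4,4T]$. On this support the maps $\Phi_{\p_i}$ and $(\mathrm{id}-isY)\circ\Phi_\p$ differ by $O(s\mu^C)$. Use $\chi$ to interpolate between them. This deforms the reference embedding of $\{0\le\tau\le2\}$ into $\cM_{d_i}$.

For $\tau\le1$ let $g^\flat$ be the metric pulled back by the deformed embedding. For $\tau\ge2$ let
\[
g^\flat=(1-\chi)\,g^\circ_{d_i}+\chi\,(g_d^\circ+ish).
\]
Interpolate between these in $1\le\tau\le2$. Outside $T/4\le x\le4T$ we have $g^\flat=g^\circ_{d_i}$. Inside this range $\tau_*\le5cT$, and by \eqref{eq:ref}
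\[
|g^\flat-g_{\p_i}|_{N+20}\lesssim e^{-\nu'T/4}+s\mu^C .
\]
So if $c$ is small in terms of $A$ and $\nu'$, Lemma~\ref{lem:correct} applies with $N+10$ derivatives. It produces a chart $g_i$ for $d_i$. By \eqref{eq:correct} this chart agrees with the reference chart for $x\le T/5$.

For $T/2\le x\le3T$, we combine \eqref{eq:ref}, \eqref{eq:ext} and Proposition~\ref{prop:wave}(a),(c) to get
\[
|\cE(g^\flat)|_{N+13}\lesssim e^{A\tau}\mu^C\bigl(s^2+se^{-\nu'T/2}e^{-\sigma v}\bigr).
\]
Now restrict to $x\ge T$ and $v\le T+1$. There $x\le2T+2$ and $\tau\le3cT$, and the cones in \eqref{eq:correct} stay in $T/2\le x\le3T$. Moreover $s\lesssim e^{-(1/4-\sigma_0)T}e^{-\sigma v}$. If $c$ is small in terms of $A$, $\nu'$ and $1/4-\sigma_0$, then \eqref{eq:correct} gives
\begin{equation}\label{eq:approx}
|g_i-g_d^\circ-ish|_3\lesssim e^{-4\tau}\mu^Cse^{-\sigma v}\qquad(x\ge T,\ v\le T+1).
\end{equation}
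We also require $e^{10\tau}s\lesssim e^{-\sigma v}$ in this region. These are the last conditions on $c$, and none of them involves $N$, $d$ or $j$.

\emph{Step 2: differences on $\Sigma_*$.}
Let $\delta$ denote the difference between the solutions with indices $i\ne i'$. By (d) and \eqref{eq:regular}, each component of $h$ gains a factor $e^{-\tau}$ for every index $u$ or $v$. Hence the tensor $g_\p^{-1}hg_\p^{-1}$ is $O(\mu^Ce^{-\sigma v})$, despite the factor $e^\tau$ in \eqref{eq:form}. Its angular block is $\qs\hs\qs+O(e^{-\tau}\mu^Ce^{-\sigma v})$.

Write both inverse metrics in the form \eqref{eq:form}, with the function $q_0$ of $g_\p$. By \eqref{eq:approx},
\[
\delta q=-(i-i')s\,g_\p^{-1}hg_\p^{-1}+O(e^{-\tau}\mu^Cse^{-\sigma v}),
\]
with two derivatives. On $\Sigma_*\cap\{x\ge T,\ v\le T+1\}$ we thus obtain from \eqref{eq:data}
\begin{equation}\label{eq:signal}
|\delta\Upsilon|\lesssim\mu^Cse^{-\sigma v},\qquad\delta X=\frac{i-i'}2\,s\,\partial_v\hs+O(e^{-cT}\mu^Cse^{-\sigma v}).
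\end{equation}

\emph{Step 3: few generators are quiet for two solutions.}
Suppose that $(v,\vartheta)$ is quiet for both $i$ and $i'$. By \eqref{eq:t3} each solution satisfies $|\partial_uX|\lesssim f(u)|X|+e^{-\tau}$. Integrating towards the past along this generator gives
\begin{equation}\label{eq:quiet}
|X|\lesssim e^{-\tau}\qquad\text{for }u\le-T/2 .
\end{equation}
In particular $|\delta X|\lesssim e^{-T/2}$ at $u=-T/2$.

Apply Lemma~\ref{lem:compare} with $u_1=u\le-T/2$. On $\mathcal P\cap\Sigma_*$ the advanced coordinate is at least $-u$. By \eqref{eq:signal} we may therefore take $\epsilon\simeq\mu^Cse^{\sigma u}\simeq\mu^Cse^{-\sigma T}e^{\sigma\tau}$.

In the difference of the equations for $\partial_uX$, every term except $\delta X*\Xb$ contains a factor $X$ or $\Omega^2$. By \eqref{eq:quiet},
\[
|\partial_u\delta X|\lesssim f(u)|\delta X|+e^{-(1-\sigma)\tau}e^{cT/10}\mu^Cse^{-\sigma T}.
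\]
Integrate from $u=-T/2$ back to $\Sigma_*$, where $\tau\ge cT$. At that point
\[
|\delta X|\lesssim e^{-T/2}+e^{-cT/2}se^{-\sigma T}=o(se^{-\sigma T}),
\]
because $\sigma<1/4$. By \eqref{eq:signal}, $|\partial_v\hs|=o(e^{-\sigma T})$ there. So $(v,\vartheta)$ lies in the exceptional set of Proposition~\ref{prop:wave}(e).

Outside a set of measure $o(1)$, the $J$ sets of quiet generators are therefore disjoint. One of them has measure at most $4\pi/J+o(1)\le1/j$.
\end{proof}

\subsection{Proof of part (ii) of the Theorem}

Let $\mathcal A_j'$ be defined like $\mathcal A_j$, with the two ends exchanged. Proposition~\ref{prop:dense} applies to it by symmetry. By Baire's theorem, the intersection of the interiors of all $\mathcal A_j$ and $\mathcal A_j'$ is a dense $G_\delta$ subset of $\cU$. Its elements satisfy the hypothesis of Proposition~\ref{prop:criterion} at both ends. So none of their extensions of class $H^1$ has a future boundary point.

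The map that reverses the sign of $k$ and pulls back by $\phi\mapsto-\phi$ is a homeomorphism of the space of data. It fixes $d_0$ and exchanges future and past. We may assume that it preserves $\cU$. Intersect our $G_\delta$ set with its image under this map. For data in the intersection, an extension of class $H^1$ would have neither future nor past boundary points, which is impossible.\qed

\appendix
\section{Constraint equations}

For $d=(\bar g,k)$ let
\[
\cC(d)=\bigl(R(\bar g)-|k|^2+(\tr k)^2-2\Lambda,\ \ 2\dv k-2\,\ud\tr k\bigr).
\]
At a solution, the kernel $\mathcal K$ of the adjoint of $D\cC$ consists of the lapses and shifts $(\mathsf n,\mathsf y)$ of the Killing fields of $\cM_d$ \cite{Mo}. On a closed manifold these fields obstruct the passage from linearised to exact data \cite{FMM}. We remove them with high frequency waves whose effective energies and momenta, in the sense of \cite{Is}, cancel.

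\begin{lemma}\label{lem:constraints}
If $\cU$ is small, then $D\cC$ is surjective on a dense subset of $\cU$. At such $d$ it has a right inverse $\mathsf R$ of finite order. For $k\ge4$ and smooth $z\in\ker D\cC$ with $\|z\|_k$ small, there is a smooth solution $d(z)$ of the constraints with $\|d(z)-d-z\|_k\lesssim\|z\|_k^2$.
\end{lemma}

\begin{proof}
Let $d\in\cU$. Restrict $D\cC$ to conformal variations of $\bar g$, and to variations of $k$ by the trace-free symmetric gradient of a vectorfield. This restriction is elliptic. After adding finitely many smooth variations we obtain a right inverse $\mathsf R$ on the range $\mathcal K^\perp$. It is bounded from $H^{k-2}$ to $H^k\times H^{k-1}$ for all $k\ge1$.

For small $z\in\ker D\cC$, the implicit function theorem gives $d(z)=d+z+\mathsf Rw(z)$ with $w(z)=O(z^2)$ and $\cC(d(z))\in\mathcal K$. These data are smooth by elliptic regularity. This proves the last two assertions when $\mathcal K=0$.

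Suppose now that $\mathcal K\ne0$. Pairing $\cC(d(z))$ with $\mathcal K$ gives a map $Q(z)=Q_2(z)+O(z^3)$ with values in $\mathcal K^*$. After an integration by parts, the quadratic form $Q_2$ is continuous on $H^1\times L^2$. At a regular zero of $Q$ the constraints hold and $D\cC$ is surjective. By scaling, it suffices to find a regular zero of $Q_2$ on a finite dimensional subspace of $\ker D\cC$.

Near a point of $\Sigma$ choose a function $\psi$ with $\ud\psi\ne0$, a cutoff $\chi$, and a unit trace-free symmetric tensor $e$ with $e(\nabla\psi,\cdot)=0$. Put
\[
z_\mu=(\dot g,\dot k)=\bigl(\mu^{-1}\chi e\cos\mu\psi,\ \hf|\ud\psi|\chi e\sin\mu\psi\bigr).
\]
Then $D\cC z_\mu$ is bounded and oscillates with frequency $\mu$, so it tends to zero in $H^{-1}$. Hence $z_\mu-\mathsf RD\cC z_\mu$ lies in $\ker D\cC$ and differs from $z_\mu$ by $o(1)$ in $H^1\times L^2$. In $Q_2$ only the principal terms survive as $\mu\to\infty$:
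\begin{align*}
Q_2(z_\mu)(\mathsf n,\mathsf y)&=-\int\mathsf n\bigl(\tfrac14|\nabla\dot g|^2+|\dot k|^2\bigr)+\dot k\cdot\nabla_{\mathsf y}\dot g+o(1)\\
&\longrightarrow-\frac14\int\chi^2|\ud\psi|\bigl(\mathsf n|\ud\psi|-\mathsf y\psi\bigr).
\end{align*}
By concentrating $\chi$, we can thus approximate the negative of each functional $\ell(\mathsf n,\mathsf y)=\mathsf n-\xi(\mathsf y)$, evaluated at any point and for any unit covector $\xi$.

No nonzero element of $\mathcal K$ satisfies $\mathsf n\ge|\mathsf y|$ everywhere. For $d_0$ this holds because the lapse of $\partial_t$ has opposite signs in the two exteriors, while $\partial_\phi$ is tangent to $\Sigma$. For nearby data it follows by compactness, since the Killing equations are of finite type.

The convex cone generated by the functionals $\ell$ therefore lies in no half-space, and so equals $\mathcal K^*$. Choose finitely many $\ell_i$, based at distinct points, whose convex hull contains $0$ in its interior. Then $(c_i)\mapsto\sum c_i^2\ell_i$ has a regular zero. Take the corresponding waves with small disjoint supports and large $\mu$. On the span of their corrections, $-Q_2$ is as close to this map as we wish. Hence $Q_2$ has a regular zero.
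\end{proof}

\begin{thebibliography}{CCDHJ}

\bibitem[CS]{CS} P. Cameron and J. Sbierski, \emph{Spherically symmetric inextendibility of weak null singularities with Christoffel symbols in $L^s_{\mathrm{loc}}$}, arXiv:2609.05167.

\bibitem[CCDHJ]{CCDHJ} V. Cardoso, J. L. Costa, K. Destounis, P. Hintz and A. Jansen, \emph{Quasinormal modes and strong cosmic censorship}, Phys. Rev. Lett. \textbf{120} (2018), 031103.

\bibitem[Ch]{Ch} D. Christodoulou, \emph{The formation of black holes in general relativity}, EMS, Z\"urich, 2009.

\bibitem[CGNS]{CGNS} J. L. Costa, P. M. Gir\~ao, J. Nat\'ario and J. D. Silva, \emph{On the occurrence of mass inflation for the Einstein--Maxwell-scalar field system with a cosmological constant and an exponential Price law}, Comm. Math. Phys. \textbf{361} (2018), 289--341.

\bibitem[DL]{DL} M. Dafermos and J. Luk, \emph{The interior of dynamical vacuum black holes I: The $C^0$-stability of the Kerr Cauchy horizon}, Ann. of Math. \textbf{202} (2025), 309--630.

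\bibitem[DSR]{DSR} M. Dafermos and Y. Shlapentokh-Rothman, \emph{Rough initial data and the strength of the blue-shift instability on cosmological black holes with $\Lambda>0$}, Class. Quantum Grav. \textbf{35} (2018), 195010.

\bibitem[DERS]{DERS} O. J. C. Dias, F. C. Eperon, H. S. Reall and J. E. Santos, \emph{Strong cosmic censorship in de Sitter space}, Phys. Rev. D \textbf{97} (2018), 104060.

\bibitem[Du]{Du} J. J. Duistermaat, \emph{Oscillatory integrals, Lagrange immersions and unfolding of singularities}, Comm. Pure Appl. Math. \textbf{27} (1974), 207--281.

\bibitem[FMM]{FMM} A. E. Fischer, J. E. Marsden and V. Moncrief, \emph{The structure of the space of solutions of Einstein's equations. I. One Killing field}, Ann. Inst. H. Poincar\'e A \textbf{33} (1980), 147--194.

\bibitem[FRS]{FRS} G. Fournodavlos, I. Rodnianski and J. Speck, \emph{Stable big bang formation for Einstein's equations: the complete sub-critical regime}, J. Amer. Math. Soc. \textbf{36} (2023), 827--916.

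\bibitem[FS]{FS} G. Fournodavlos and V. Schlue, \emph{Stability of the expanding region of Kerr de Sitter spacetimes}, arXiv:2408.02596.

\bibitem[Fr]{Fr} H. Friedrich, \emph{On the regular and the asymptotic characteristic initial value problem for Einstein's vacuum field equations}, Proc. Roy. Soc. London A \textbf{375} (1981), 169--184.

\bibitem[GLS]{GLS} G. J. Galloway, E. Ling and J. Sbierski, \emph{Timelike completeness as an obstruction to $C^0$-extensions}, Comm. Math. Phys. \textbf{359} (2018), 937--949.

\bibitem[Gu]{Gu} S. Gurriaran, \emph{Non-linear instability of the Kerr Cauchy horizon near $i_+$}, arXiv:2603.17911.

\bibitem[HPV]{HPV} P. Hintz, O. Petersen and A. Vasy, \emph{Conditional non-linear stability of Kerr--de Sitter spacetimes in the full subextremal range}, arXiv:2508.06620.

\bibitem[HV17]{HV17} P. Hintz and A. Vasy, \emph{Analysis of linear waves near the Cauchy horizon of cosmological black holes}, J. Math. Phys. \textbf{58} (2017), 081509.

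\bibitem[HV18]{HV18} P. Hintz and A. Vasy, \emph{The global non-linear stability of the Kerr--de Sitter family of black holes}, Acta Math. \textbf{220} (2018), 1--206.

\bibitem[HV24]{HV24} P. Hintz and A. Vasy, \emph{Stability of the expanding region of Kerr--de Sitter spacetimes and smoothness at the conformal boundary}, arXiv:2409.15460.

\bibitem[Is]{Is} R. A. Isaacson, \emph{Gravitational radiation in the limit of high frequency. II}, Phys. Rev. \textbf{166} (1968), 1272--1280.

\bibitem[LS]{LS} J. Luk and J. Sbierski, \emph{The formation of a weak null singularity in the interior of generic rotating black holes}, arXiv:2604.04877.

\bibitem[Mo]{Mo} V. Moncrief, \emph{Spacetime symmetries and linearization stability of the Einstein equations. I}, J. Math. Phys. \textbf{16} (1975), 493--498.

\bibitem[NZ]{NZ} S. Nonnenmacher and M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. \textbf{203} (2009), 149--233.

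\bibitem[OAI]{OAI} OpenAI, \emph{Generic future inextendibility with square-integrable connection near a fixed Kerr spacetime}, preprint, September 2026, github.com/openai/math.

\bibitem[Sb15]{Sb15} J. Sbierski, \emph{Characterisation of the energy of Gaussian beams on Lorentzian manifolds: with applications to black hole spacetimes}, Anal. PDE \textbf{8} (2015), 1379--1420.

\bibitem[Sb18]{Sb18} J. Sbierski, \emph{On the proof of the $C^0$-inextendibility of the Schwarzschild spacetime}, J. Phys. Conf. Ser. \textbf{968} (2018), 012012; numbering as in arXiv:1711.11380.

\bibitem[Sch]{Sch} V. Schlue, \emph{Decay of the Weyl curvature in expanding black hole cosmologies}, Ann. PDE \textbf{8} (2022), Paper No. 9; arXiv:1610.04172.

\end{thebibliography}

\end{document}
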